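\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}^2}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Nowhere continuous solutions of the Boltzmann equation]{Nowhere Continuous Solutions of the Boltzmann Equation with Long-Range Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that partial regularity fails for the renormalized solutions of the non cut-off Boltzmann equation in the whole space, for every inverse-power potential $r^{-(p-1)}$ with $p>2$. For a generic datum of finite mass, energy, moment of inertia and entropy, no solution is continuous over any open subset of space-time, and the mass density is unbounded on every such subset. The data may be taken smooth, bounded and arbitrarily small. For the Landau equation with Coulomb interactions the same holds with H\"older continuity in place of continuity. The singularities occur at finite velocities, and they are created by the collisions.
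\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main theorems, and earlier work}

In 1934, Leray \cite{Leray} constructed global weak solutions of the Navier--Stokes equations and showed that they are smooth outside a small, bounded, closed set of times. In 1982, Caffarelli--Kohn--Nirenberg \cite{CKN} confined the singularities of suitable weak solutions to a closed subset of space-time of vanishing one-dimensional measure. Kinetic theory has counterparts of Leray's solutions. DiPerna--Lions \cite{DL} built global renormalized solutions of the Boltzmann equation with angular cut-off in 1989. Villani \cite{V96} treated the Landau equation in 1996, and Alexandre--Villani \cite{AV} treated the Boltzmann equation for long-range interactions in 2002.

With a cut-off there is no smoothing, and singularities of the data are transported \cite{BD}. For long-range interactions, however, the collision operator is a fractional diffusion in the velocity variable \cite{ADVW}, and the equation is hypoelliptic. It is then natural to ask for a theorem like those of \cite{Leray,CKN}. Does a renormalized solution become regular after some time? Is it at least regular over some open subset of space-time? To our knowledge neither question has been decided for the spatially inhomogeneous equation. In this paper we answer both in the negative, in the whole space and in the class of data for which these solutions were constructed.

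We consider the \emph{Boltzmann equation}
\begin{equation}\label{eq}
\partial_t f+v\cdot\nabla_x f=\cQ(f,f),\qquad f(0,x,v)=f_0(x,v),
\end{equation}
for a density $f(t,x,v)\ge0$ with $x,v\in\R^3$. The collision operator is
\[
\cQ(f,g)(v)=\int_{\R^3}dv_*\int_{\sph}d\sigma\, B(v-v_*,\sigma)\,\big[f(v_*')g(v')-f(v_*)g(v)\big],
\]
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We write $\theta$ for the angle between $\sigma$ and $v-v_*$, and $\rho(t,x)=\int f\,dv$ for the mass density.

\subsection{The kernels and the results}
We assume that $B=|v-v_*|^\gamma\, b(\cos\theta)$. After the usual symmetrization $b$ vanishes for $\theta>\pi/2$, and we suppose that
\begin{equation}\label{kernel}
c_b\,\theta^{-1-2s}\le \sin\theta\; b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad 0<\theta\le\frac\pi2,
\end{equation}
for some $c_b>0$ and $s\in(0,1)$. Our conditions on the exponents are
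\begin{equation}\label{range}
\kappa:=\gamma+2s\in(-1,1),\qquad \kappa(1-\kappa)<2s(3-2\kappa).
\end{equation}
They imply $-3<\gamma<1$, and the second is automatic when $\kappa\le0$. The potential $r^{-(p-1)}$ has $s=1/(p-1)$, $\gamma=1-4s$ and $\kappa=1-2s$. Hence \eqref{range} holds for \emph{every} $p>2$.

For the Coulomb potential, $p=2$, the operator $\cQ$ is replaced by Landau's:
\begin{equation}\label{landau}
\cQ(f,g)=\nabla_v\cdot\int_{\R^3}dv_*\,\frac{\Pi(v-v_*)}{|v-v_*|}\big[f(v_*)\nabla g(v)-g(v)\nabla f(v_*)\big].
\end{equation}
Here $\Pi(z)$ is the orthogonal projection onto $z^\perp$. In this case we set $s=1$, $\gamma=-3$ and $\kappa=-1$.

Let $h(y)=y\log(1+y)$ and $\ang v=\sqrt{1+|v|^2}$. For $\ell\ge2$ we use the distance
\[
d_\ell(f,g)=\int_{\R^6}dx\,dv\,\Big\{\big(\ang x^\ell+\ang v^\ell\big)|f-g|+|h(f)-h(g)|\Big\},
\]
and we let $X_\ell$ be the set of $f\ge0$ with $d_\ell(f,0)<\infty$. This is a complete metric space. The space $X_2$ consists of the data with finite mass, energy, moment of inertia and entropy, which is the class used in \cite{DL,V96,AV}.

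The word \emph{solution} will refer to Definition \ref{def:sol} below. It retains only a few of the properties of the global renormalized solutions constructed in \cite{V96,AV,AV04}, and it allows a defect measure. In particular, every $f_0\in X_2$ has a solution on $[0,\infty)$.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{kernel} and \eqref{range}. Let $2\le\ell<k_*$, where $k_*>2$ is given by \eqref{exponents}; for inverse-power potentials $k_*=2+2\min\{s,1-s\}$. There is a dense $G_\delta$ set $\mathcal G\subset X_\ell$ with the following property. Let $f_0\in\mathcal G$, let $0<T\le\infty$, and let $f$ be any solution of \eqref{eq} on $[0,T)$. Then for every nonempty open set $U\subset(0,T)\times\R^3_x$:
\begin{enumerate}
\item[(i)] $f$ does not agree almost everywhere on $U\times\R^3_v$ with a continuous function;
\item[(ii)] $\rho\notin L^\infty(U)$.
\end{enumerate}
Moreover, for each $\varepsilon>0$ there is $g\in C^\infty(\R^6)$, supported in $\{|x|\ge1/\varepsilon,\ |v|\ge1/\varepsilon\}$, with
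\[
0\le g\le\varepsilon,\qquad \int_{\R^6}dx\,dv\,\big(\ang x^\ell+\ang v^\ell\big)\,g\le\varepsilon,
\]
such that $\mathcal G$ contains every $f_0\in X_\ell$ with $f_0\ge g$.
\end{theorem}

\begin{theorem}\label{mainL}
For the Landau operator \eqref{landau}, Theorem \ref{main} holds with $\ell=2$ and with \emph{(i)} replaced by:
\begin{enumerate}
\item[(i$'$)] $f$ does not agree almost everywhere on $U\times\R^3_v$ with a function that is H\"older continuous on each compact subset.
\end{enumerate}
\end{theorem}

The continuity excluded in (i) involves no decay and no uniformity as $|v|\to\infty$. Thus there are singularities at finite velocities over every open set. They are produced by the collision operator, because free transport keeps smooth data smooth. For example, $e^{-|x-tv|^2-|v|^2}$ is an exact solution of \eqref{eq}. After adding $g$ to its initial value the datum is still smooth, positive and bounded, but no solution has a regular point $(t,x)$ with $t>0$.

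\subsection{Review of the regularity theory}
For spatially homogeneous solutions, partial regularity in time was proved by Golse--Gualdani--Imbert--Vasseur \cite{GGIV} for the Landau equation, and by Golse--Imbert--Silvestre \cite{GIS} for very soft potentials. Blow-up was then excluded by Guillen--Silvestre \cite{GuS} and Imbert--Silvestre--Villani \cite{ISV}. For soft potentials, He--Ji \cite{HJ} showed that slow decay in velocity limits the gain of Sobolev regularity.

For spatially dependent renormalized solutions, Alexandre--Villani \cite{AV} proved the appearance of strong compactness. Ars\'enio--Masmoudi \cite{AM} obtained a small amount of local Sobolev regularity for $f/(1+f)$. Theorem \ref{main} shows that such estimates can never be improved as far as continuity. Luo--Nie \cite{LN} have announced that the defect measure vanishes for hard potentials; our argument does not depend on whether it does.

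Smoothness is known under further assumptions. Imbert--Silvestre \cite{IS} proved $C^\infty$ estimates when $0\le\gamma+2s\le2$, provided that the mass, energy and entropy densities stay bounded and the mass density stays away from zero. By (ii), this hypothesis fails generically in $X_2$, even locally. Henderson--Snelson--Tarfulea \cite{HST} built classical solutions for short times from rough data with enough pointwise decay in $v$. Chaturvedi \cite{Ch} built global smooth solutions near vacuum in strongly weighted spaces, and Golding--Henderson--Silvestre \cite{GHS} gave a continuation criterion in a weighted $L^\infty$ norm.

On the negative side, implosions from smooth data have recently been constructed for the Landau equation with $\gamma>\sqrt3$ \cite{BCG}, and for the non cut-off Boltzmann equation with very hard potentials \cite{VH}. These kernels lie outside the inverse-power family. For hard spheres, non-uniqueness of renormalized solutions was obtained in \cite{OAI}.

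Our construction has several precedents. Sending ever faster packets from spatial infinity to a prescribed point is the dispersive blow-up of Bona--Saut \cite{BS}. Converging beams were used by Chen--Holmer \cite{CH} to prove ill-posedness with cut-off through the loss term; see also Chen--Guo--Shen--Zhang \cite{CGSZ}. Kassmann--Weidner \cite{KW} used distant velocities to disprove the Harnack inequality for linear nonlocal kinetic equations. The difficulty specific to our problem is that the beams must cross a nonlinear solution which is not known to be unique, stable or bounded, and which diffuses them along the way.

\subsection{Limitations and further questions}
Our data have only a limited number of moments, and the proof uses the whole space. We say nothing about blow-up from Schwartz data or about the torus. We do not prescribe the velocities at which the discontinuities occur. We do not know whether the second condition in \eqref{range} is needed, or whether (i) holds for the Landau equation.

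\section{Notation, weak formulation, the main estimates, and the strategy}

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. In Section \ref{sec:op} the implicit constants depend only on the kernel. Afterwards they may also depend on the solution, the point $P$ and the exponents, but never on the scales $r$ and $V$. For $P=(t_0,x_0)$ we put
\[
Z_r(P)=(t_0-r,t_0+r)\times B_r(x_0).
\]
The Boltzmann and Landau cases are treated together, so that $-1\le\kappa<1$.

\subsection{Weak formulation}
For a test function $\phi(v)$ and $z=v-v_*$, define
\[
\cT\phi(v,v_*)=\int_{\sph}d\sigma\,B(z,\sigma)\,\big[\phi(v')-\phi(v)\big],\qquad S(z)=C_S|z|^\gamma .
\]
The azimuthal integration is performed first, and
\[
C_S=2\pi\int_0^{\pi/2}d\theta\,\sin\theta\,b(\cos\theta)\big[\cos^{-3-\gamma}(\theta/2)-1\big]\in(0,\infty).
\]
In the Landau case we define instead
\[
\cT\phi(v,v_*)=\frac{\Pi(z):\nabla^2\phi(v)}{|z|}-\frac{4\,z\cdot\nabla\phi(v)}{|z|^3},\qquad S=8\pi\delta_0 .
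\]
In both cases,
\begin{equation}\label{sign}
\cT\phi(v,v_*)\ge0\quad\text{if }\phi\ge0\text{ and }v\notin\operatorname{supp}\phi .
\end{equation}
For $\lambda>0$ let $\beta_\lambda(y)=\lambda y/(\lambda+y)$. On $[0,\infty)$ this function is increasing, concave and $1$-Lipschitz, and $0\le\beta_\lambda(y)\le\min\{y,\lambda\}$.

\begin{definition}\label{def:sol}
A function $f\ge0$ is a \emph{solution} of \eqref{eq} on $[0,T)$ if the following hold.
\begin{enumerate}
\item[(a)] $f\in C([0,T);\mathcal D'(\R^6))$, the integral $\int f\ang v^2dx\,dv$ is bounded on compact subsets of $[0,T)$, and $f(t)\to f_0$ in $L^1_{loc}$ as $t\to0$.
\item[(b)] $\partial_t\rho+\nabla_x\cdot\int vf\,dv=0$ in $\mathcal D'((0,T)\times\R^3)$.
\item[(c)] For all $\lambda>0$ and all nonnegative $\phi\in C_c^\infty((0,T)\times\R^6)$,
\begin{multline}\label{super}
-\int dt\,dx\,dv\,\beta_\lambda(f)\,(\partial_t+v\cdot\nabla_x)\phi\\
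\ge\int dt\,dx\,dv_*\,f_*\Big\{\int dv\,\beta_\lambda(f)\,\cT\phi(v,v_*)-\lambda\,(S*\phi)(v_*)\Big\}.
\end{multline}
\end{enumerate}
\end{definition}

Here $f_*=f(t,x,v_*)$, and $\cT$ and the convolution act on the velocity variable. The negative part of the right side of \eqref{super} is integrable by (a) and Proposition \ref{upper} below. The Appendix checks that the solutions of \cite{V96,AV,AV04} satisfy this definition.

\subsection{Main estimates}
We will use the exponents
\begin{equation}\label{exponents}
\begin{gathered}
\mu=\frac{4}{3-\kappa}\ \text{ if }\kappa\le0,\qquad \mu=\frac{4-2\kappa}{3-2\kappa}\ \text{ if }\kappa\ge0,\\
a_*=\min\Big\{2,\ \frac{1-\gamma}{2s},\ \frac{1-\gamma}{2-\mu},\ \frac{3-\gamma}2\Big\},\qquad k_*=\kappa-1+2a_* .
\end{gathered}
\end{equation}
Note that $1\le\mu<2$. In the Boltzmann case $k_*>2$, because each term in the minimum exceeds $a_0=(3-\kappa)/2$. For the first and the last term this follows from $\kappa>-1$ and $\gamma<\kappa$. For the second,
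\begin{equation}\label{gap}
1-\gamma-2sa_0=(1-\kappa)(1-s)>0 .
\end{equation}
For the third, $1-\gamma-(2-\mu)a_0$ equals $2s$ if $\kappa\le0$, and equals $2s-\kappa(1-\kappa)/(3-2\kappa)$ if $\kappa\ge0$; this is positive by \eqref{range}. When $\gamma=1-4s$ one finds $a_*=\min\{2,1+2s\}$, which gives the value of $k_*$ in Theorem \ref{main}. In the Landau case $a_*=k_*=2$.

The first estimate converts continuity, which is local in $v$, into a bound that involves all velocities.

\begin{lemma}\label{morrey}
Suppose that a solution $f$ is continuous on $U\times\R^3$, where $U$ is open and nonempty. Then there is a nonempty open $U'\subset U$ such that, for each $P\in U'$ and all small $r$,
\begin{equation}\label{morreyest}
\int_{Z_r(P)}dt\,dx\int_{\R^3}dv\,\ang v^\kappa f\lesssim r^{3+\alpha}
\end{equation}
with $\alpha=0$. If $f$ is H\"older continuous on each compact subset of $U\times\R^3$, then this holds with some $\alpha>0$.
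\end{lemma}

The second estimate passes from an average in time to each fixed time.

\begin{lemma}\label{mass}
Suppose that a solution satisfies \eqref{morreyest} with $\alpha=0$ at $P=(t_0,x_0)$. Then for all small $r$,
\begin{equation}\label{massest}
\sup_{|t-t_0|\le r}\ \int_{B_r(x_0)}dx\,\rho(t,x)\lesssim r^{\mu}.
\end{equation}
\end{lemma}

The third estimate concerns the beams, which we now define. Fix a unit vector $e$ and a nonzero $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$. Take a point $P=(t_0,x_0)$ with $t_0>0$, exponents $0<a<a_*$ and $k>2$, and an integer $V\ge2$. Set
\[
\delta=V^{-a},\qquad \lambda=\delta^{-3}V^{-k-4},\qquad t_j=t_0+\frac{j\delta}V\quad(1\le j\le V),
\]
and
\begin{equation}\label{beam}
\phi_j(t,x,v)=\chi\Big(\frac{x-x_0-(t-t_j)v}\delta\Big)\,\chi\Big(\frac vV-4e\Big),\qquad \Phi=\sum_{j=1}^V\phi_j .
\end{equation}
Each $\phi_j$ solves the free transport equation and is supported where $3V\le|v|\le5V$. The supports are disjoint, since $|t_i-t_j||v|\ge3\delta$ there when $i\ne j$. The \emph{beam} $(P,a,k,V)$ is the function $\lambda\Phi(0,\cdot,\cdot)$. Its mass is $(\int\chi)^2V^{-k}$. We say that $f_0$ \emph{carries} this beam if
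\begin{equation}\label{carry}
\int_{\R^6}dx\,dv\,\beta_\lambda(f_0)\,\Phi(0,x,v)>c_0V^{-k},\qquad c_0=\frac14\Big(\int\chi^2\Big)^2 .
\end{equation}

\begin{lemma}\label{arrival}
Suppose that a solution on $[0,T)$ satisfies \eqref{massest} at $P\in(0,T)\times\R^3$. Let $0<a<a_*$ and $k>2$. If $V$ is large enough and $f_0$ carries the beam $(P,a,k,V)$, then
\begin{equation}\label{arrivalest}
\int_{Z_{6\delta}(P)}dt\,dx\int_{3V\le|v|\le5V}dv\,f\ \ge\ \frac{c_0}2\,\delta\,V^{-k-1}.
\end{equation}
\end{lemma}

\subsection{Overview of the proof, and plan of the paper}
The exponents have a simple heuristic explanation. A particle of speed $V$ which crosses a layer of gas of unit thickness is deflected by an angle of about $V^{-(1-\gamma)/2s}$. So a beam can be focused into a ball of any radius $\delta$ much larger than this. In return, fast particles act on slow ones as a diffusion of strength $V^\kappa$ per unit density. A beam of mass $V^{-2}$, the most that the energy allows, therefore delivers a total amount of diffusion $V^{\kappa-3}\delta^{-2}$ at its focus. This is large when $\delta\ll V^{-a_0}$, and then the slow particles are redistributed in a vanishing time. By \eqref{gap} the two requirements on $\delta$ are compatible.

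An arbitrary weak solution might concentrate near the focus and block the beam, and we cannot rule this out. The proof shows instead that such a concentration would itself destroy continuity. If $f$ is continuous, then Lemmas \ref{morrey} and \ref{mass} limit the mass near the focus. By Lemma \ref{arrival} the beam then arrives, and its arrival contradicts Lemma \ref{morrey}. The beam is divided into $V$ consecutive pulses in order to keep its amplitude small and, for very soft potentials, to weaken its collisions with particles that travel alongside it.

Section \ref{sec:op} contains two estimates for $\cT$. Lemmas \ref{morrey} and \ref{mass} are proved in Section \ref{sec:cont}, and Lemma \ref{arrival} in Section \ref{sec:beam}. The theorems are proved in Section \ref{sec:end}.

\section{Upper and lower bounds for the dual collision operator}\label{sec:op}

For $\phi\ge0$ we measure the possible loss in \eqref{super} by
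\[
\cL\phi(v_*)=\int_{\R^3}dv\,\max\{-\cT\phi(v,v_*),0\}+(S*\phi)(v_*).
\]
As in Gressman--Strain \cite{GS}, we split the angular integral according to the size of $|v'-v|$ rather than that of $\theta$. This produces the weight of order $\gamma+2s$.

\begin{proposition}\label{upper}
Let $w>0$, and let $\phi\ge0$ be smooth with $|\nabla^i\phi|\le Aw^{-i}$ for $i=0,1,2$. Then
\begin{equation}\label{pointwise}
|\cT\phi(v,v_*)|\lesssim A\,w^{-2s}|v-v_*|^\kappa\qquad\text{if }|v-v_*|\ge w .
\end{equation}
If in addition $\phi$ is supported in $B_{2w}(u)$, then for all $v_*$,
\begin{equation}\label{lossest}
\cL\phi(v_*)\lesssim A\,w^{3-2s}\big(w+|v_*-u|\big)^\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Consider first the Boltzmann case. We have $|v'-v|=|z|\sin(\theta/2)$, and the azimuthal average of $v'-v$ is $-z\sin^2(\theta/2)$. By Taylor's formula, the azimuthal average of $\phi(v')-\phi(v)$ is at most a constant times
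\[
A\min\big\{1,\ \theta^2(1+|z|/w)^2\big\}
\]
in absolute value. Integrating against $\theta^{-1-2s}d\theta$ gives
\[
|\cT\phi|\lesssim A|z|^\gamma(1+|z|/w)^{2s},
\]
which proves \eqref{pointwise}. The same bound holds for $S(z)\phi(v)$. By \eqref{sign}, it remains to integrate this bound over $v\in B_{2w}(u)$. If $|v_*-u|\ge4w$, then $|z|\approx|v_*-u|$ on this ball, and \eqref{lossest} follows. Otherwise $|z|\le6w$, and since $\gamma>-3$ the integral is at most a constant times $Aw^{3+\gamma}=Aw^{3-2s}w^\kappa$.

In the Landau case $|\cT\phi|\lesssim A(|z|^{-1}w^{-2}+|z|^{-2}w^{-1})$, which gives \eqref{pointwise}, and $S*\phi=8\pi\phi$. If $|v_*-u|\ge4w$, then $\phi(v_*)=0$ and we conclude as before. Otherwise $\cL\phi(v_*)\lesssim A$, which is \eqref{lossest} for $s=1$ and $\kappa=-1$.
\end{proof}

The next proposition provides one test function which detects all fast collision partners with the same sign, whatever their direction.

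\begin{proposition}\label{lower}
Let $F\in L^1(\R^3)$ be nonnegative with $\int F>0$. There are $c,\eta,K>0$ and a nonnegative $\psi\in C_c^\infty(B_K)$ with the following property. If $0\le G\le1$ on $\R^3$ and $|G-F|\le\eta$ on $B_K$, then for all $v_*$,
\begin{equation}\label{lowerest}
\int_{\R^3}dv\,G(v)\,\cT\psi(v,v_*)-(S*\psi)(v_*)\ \ge\ c\ang{v_*}^\kappa-K\ind_{|v_*|\le K}.
\end{equation}
\end{proposition}

\begin{proof}
Fix a nonnegative $\Psi\in C_c^\infty(B_6)$. In the Boltzmann case we take $\Psi=0$ on $B_1$ and $\Psi=1$ on $\{2\le|v|\le5\}$. In the Landau case we take $\Psi(v)=|v|^2$ on $B_1$. Let $\psi(v)=\Psi(v/R)$ with $R\ge1$. We claim that for $|v_*|\ge12R$,
\begin{equation}\label{twosided}
\cT\psi(v,v_*)\ge R^{-2s}|v_*|^\kappa\big(c_1\ind_{|v|<R}-C_1\ind_{R\le|v|<6R}\big),
\end{equation}
with $c_1,C_1>0$ independent of $R$.

For $|v|\ge6R$ this is \eqref{sign}. For $|v|<6R$ we have $|z|\approx|v_*|$, so \eqref{pointwise} covers the range $R\le|v|<6R$. Now let $|v|<R$, so that $|z|\ge11R$. In the Boltzmann case $\psi(v)=0$, while $\psi(v')=1$ whenever $3R\le|z|\sin(\theta/2)\le4R$. These angles lie in $(0,\pi/2)$, so \eqref{kernel} gives $\cT\psi\gtrsim|z|^\gamma(R/|z|)^{-2s}$. In the Landau case
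\[
\cT\psi=R^{-2}\big(4|z|^{-1}-8|z|^{-3}z\cdot v\big)\ge3R^{-2}|z|^{-1}.
\]
This proves \eqref{twosided}.

Choose $R$ so large that $c_1\int_{B_R}F>C_1\int_{|v|\ge R}F$. If $\eta$ is small and $|G-F|\le\eta$ on $B_{6R}$, then \eqref{twosided} gives
\[
\int dv\,G\,\cT\psi\ge2c\ang{v_*}^\kappa\qquad\text{for }|v_*|\ge12R,
\]
with $c>0$ independent of $G$. Also $(S*\psi)(v_*)=O(|v_*|^\gamma)$ at infinity, and $\gamma<\kappa$. Hence the left side of \eqref{lowerest} is at least $c\ang{v_*}^\kappa$ outside a fixed ball. Inside that ball it is at least $-\cL\psi(v_*)$, which is bounded by \eqref{lossest}. It remains to take $K\ge6R$ large.
\end{proof}

\section{Consequences of continuity}\label{sec:cont}

\subsection{The space-time estimate}
\begin{proof}[Proof of Lemma \ref{morrey}]
If $f$ vanishes on $U\times\R^3$, there is nothing to prove. Otherwise the points $P\in U$ with $f(P,\cdot)\not\equiv0$ form a nonempty open set. Since $\rho$ is finite almost everywhere, this set contains a point $P_1$ with $f(P_1,\cdot)\in L^1(\R^3)$.

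Apply Proposition \ref{lower} to $F=\beta_1(f(P_1,\cdot))$. By continuity, $P_1$ has an open neighborhood $U'$, with compact closure in $U$, such that $|\beta_1(f)-F|\le\eta$ on $U'\times B_K$. Furthermore $f$ is bounded on $U'\times B_K$. In the H\"older case, let $\alpha\in(0,1]$ be a H\"older exponent of $f$ on this set. Otherwise let $\alpha=0$.

Let $P\in U'$ and $Z_{2r}(P)\subset U'$, with $r\le1$. Choose $\zeta\in C_c^\infty(Z_{2r}(P))$ with $0\le\zeta\le1$, with $\zeta=1$ on $Z_r(P)$, and with $|\nabla_{t,x}\zeta|\lesssim1/r$. We use \eqref{super} with $\lambda=1$ and $\phi=\zeta(t,x)\psi(v)$. The function $\beta_1(f(P,v))$ does not depend on $(t,x)$, so the left side of \eqref{super} equals
\[
-\int dt\,dx\,dv\,\big[\beta_1(f(t,x,v))-\beta_1(f(P,v))\big]\,\psi(v)\,(\partial_t+v\cdot\nabla_x)\zeta .
\]
This is $O(r^{3+\alpha})$. By \eqref{lowerest} with $G=\beta_1(f(t,x,\cdot))$, the right side is at least
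\[
c\int_{Z_r(P)}dt\,dx\int_{\R^3} dv_*\,\ang{v_*}^\kappa f_*-K\int_{Z_{2r}(P)}dt\,dx\int_{B_K}dv_*\,f_* .
\]
The last term is $O(r^4)$, and \eqref{morreyest} follows.
\end{proof}

\subsection{The estimate at fixed times}
\begin{proof}[Proof of Lemma \ref{mass}]
Take $\xi\in C_c^\infty(B_{2r}(x_0))$ with $0\le\xi\le1$, with $\xi=1$ on $B_r(x_0)$, and with $|\nabla\xi|\lesssim1/r$. Let $m(t)=\int\rho\,\xi\,dx$. By Definition \ref{def:sol}(a), $m$ is continuous. By (b), its weak derivative is $m'=\int f\,v\cdot\nabla\xi\,dx\,dv$. Hence, for $|t-t_0|\le r$ and $0<\tau\le r$,
\[
m(t)\le\int_t^{t+\tau}dt'\,\Big(\frac{m}{\tau}+|m'|\Big)\lesssim\int_t^{t+\tau}dt'\int_{B_{2r}(x_0)}dx\int_{\R^3}dv\,f\,\Big(\frac1\tau+\frac{\ang v}r\Big).
\]
Let $N\ge1$. We use \eqref{morreyest} on $Z_{2r}(P)$ where $\ang v\le N$, and the energy bound where $\ang v>N$. With $\kappa_-=\max\{-\kappa,0\}$, this gives
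\[
m(t)\lesssim\frac{N^{\kappa_-}r^3}{\tau}+N^{1-\kappa}r^2+\frac1{N^2}+\frac{\tau}{rN}.
\]
If $\kappa\le0$, take $N=r^{-2/(3-\kappa)}$ and $\tau=r/N$. Then all four terms equal $r^\mu$. If $\kappa>0$, take $N=r^{-2/(3-2\kappa)}$ and $\tau=r^2N^{1/2}$; we have $\tau\le r$ because $\kappa<1$. Then the first, second and fourth terms equal $r^\mu$, and the third is smaller.
\end{proof}

\section{Propagation of a focusing beam}\label{sec:beam}

This section proves Lemma \ref{arrival}. Fix $T'\in(t_0,T)$, and let $V$ be so large that $6\delta<\min\{t_0,T'-t_0\}$. The mass and the energy are bounded on $[0,T']$. So \eqref{massest} extends to
\begin{equation}\label{massall}
\int_{B_r(x_0)}dx\,\rho(t,x)\lesssim\min\{1,r^\mu\}\qquad\text{for all }t\in[0,T']\text{ and }r\ge|t-t_0| .
\end{equation}
We will repeatedly use the elementary bound
\begin{equation}\label{elem}
\int_{y_1}^{y_2}y^{q}\,\frac{dy}y\le(y_1^q+y_2^q)\log\frac{y_2}{y_1},\qquad q\in\R,\quad 0<y_1<y_2 .
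\end{equation}

\subsection{Reduction to an estimate of the losses}
Define
\[
Y_j(t)=\int dx\,dv\,\beta_\lambda(f)\,\phi_j,\qquad E_j(t)=\lambda\int_0^tdt'\int dx\,dv_*\,f_*\,\cL\phi_j(v_*).
\]
Apply \eqref{super} to $\phi_j$ multiplied by a nonnegative test function of $t$. Since $\phi_j$ solves the free transport equation and $0\le\beta_\lambda\le\lambda$, we find $(Y_j+E_j)'\ge0$ in the sense of distributions. Also $Y_j(t)\to Y_j(0)$ as $t\to0$, by Definition \ref{def:sol}(a). Therefore
\[
Y_j(t)\ge Y_j(0)-E_j(t_j)\qquad\text{for almost every }t\in(0,t_j).
\]
For $t\in(t_{j-1},t_j)$, the function $\phi_j(t)$ is supported where $|x-x_0|<6\delta$. We integrate over this interval, which has length $\delta/V$, and sum over $j$. Using $\beta_\lambda(f)\phi_j\le f$ and \eqref{carry}, we obtain
\[
\int_{Z_{6\delta}(P)}dt\,dx\int_{3V\le|v|\le5V}dv\,f\ \ge\ \frac\delta V\Big(c_0V^{-k}-\sum_{j=1}^VE_j(t_j)\Big).
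\]
It thus suffices to prove that
\begin{equation}\label{goal}
\mathcal E:=V^k\sum_{j=1}^VE_j(t_j)\longrightarrow0\qquad\text{as }V\to\infty .
\end{equation}

For $0<t<t_j$ we introduce
\[
\tau_j=t_j-t,\qquad R_j=\delta+V\tau_j,\qquad w_j=\frac{V\delta}{R_j}.
\]
Then $\delta\le R_j\lesssim V$ and $1/w_j=1/V+\tau_j/\delta$. In particular $|\nabla_v^i\phi_j|\lesssim w_j^{-i}$ for $i\le2$. The function $\phi_j(t,x,\cdot)$ is supported in the ball of radius $\min\{V,\delta/\tau_j\}\le2w_j$ with center
\[
u_j=4Ve\quad\text{if }V\tau_j\le\delta,\qquad u_j=\frac{x_0-x}{\tau_j}\quad\text{if }V\tau_j>\delta .
\]
Let $\Omega_j(t)$ be the set of $x$ for which $\phi_j(t,x,\cdot)\not\equiv0$. By \eqref{beam}, for $x\in\Omega_j(t)$ we have
\begin{equation}\label{geometry}
|x-x_0|<5R_j,\qquad 2V\le|u_j|\le6V .
\end{equation}
Since $V^k\lambda w_j^3=V^{-1}R_j^{-3}$, the estimate \eqref{lossest} gives
\begin{equation}\label{Esum}
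\mathcal E\lesssim\frac1V\sum_{j=1}^V\int_0^{t_j}\frac{dt}{R_j^3\,w_j^{2s}}\int_{\Omega_j(t)}dx\int_{\R^3}dv_*\,f_*\,\big(w_j+|v_*-u_j|\big)^\kappa .
\end{equation}
We split the right side into the part $I$ where $|v_*|\le V$ and the part $II$ where $|v_*|>V$.

\subsection{Slow collision partners}
In $I$ we have $w_j+|v_*-u_j|\approx V$, by \eqref{geometry} and $w_j\le V$. Also $|t-t_0|\le\tau_j+\delta\le R_j$, so \eqref{massall} applies with $r=5R_j$. In each term we change variables from $t$ to $R=R_j$, so that $|dt|=dR/V$. With \eqref{elem} and $s\le1$ we get
\begin{equation}\label{Iest}
\begin{split}
I&\lesssim V^{\gamma-1}\delta^{-2s}\int_\delta^{CV}R^{2s-2}\min\{1,R^\mu\}\,\frac{dR}R\\
&\lesssim\big(V^{\gamma-1+2sa}+V^{\gamma-1+(2-\mu)a}\big)\log V .
\end{split}
\end{equation}
Both exponents are negative, because $a<a_*$.

\subsection{Fast collision partners}
Suppose first that $\kappa\ge0$. For $|v_*|>V$ we have $(w_j+|v_*-u_j|)^\kappa\lesssim|v_*|^\kappa\le V^{\kappa-2}|v_*|^2$. The energy bound and the same change of variables give
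\begin{equation}\label{IIhard}
II\lesssim V^{\gamma-3}\delta^{-2s}\int_\delta^{CV}R^{2s-2}\,\frac{dR}R\lesssim V^{\gamma-3+2a}\log V .
\end{equation}
This tends to zero since $2a<3-\gamma$.

Now suppose that $-1\le\kappa<0$. At each time, the total mass of the particles with $|v_*|>V$ is $O(V^{-2})$. Let $II_1$ be the contribution of the times $t\ge t_0-\delta$, and let $II_2$ be the rest.

In $II_1$ we have $R_j\le3V\delta$, and we use $(w_j+|v_*-u_j|)^\kappa\le w_j^\kappa$. This gives
\begin{equation}\label{IInear}
II_1\lesssim V^{-3}\int_\delta^{3V\delta}R^{-2}\Big(\frac{V\delta}R\Big)^\gamma\,\frac{dR}R\lesssim\big(V^{\gamma-3+2a}+V^{-5+2a}\big)\log V ,
\end{equation}
which tends to zero because $a<\min\{2,(3-\gamma)/2\}$.

In $II_2$ we use the fact that one particle cannot travel alongside many pulses at once. Put $\tau=t_0-t>\delta$ and $w=\delta/\tau$. For every $j$,
\[
\tau\le\tau_j\le2\tau,\qquad R_j\approx V\tau,\qquad w_j\approx w,\qquad u_j=\frac{x_0-x}{\tau_j}.
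\]
Fix $(t,x)$, and let $J$ be the set of indices $j$ with $x\in\Omega_j(t)$. For $i,j\in J$, \eqref{geometry} gives
\[
|u_i-u_j|=|u_j|\,\frac{|\tau_i-\tau_j|}{\tau_i}\ge2V\,\frac{|i-j|\,\delta/V}{2\tau}=|i-j|\,w .
\]
So any $n$ of these points form a set of diameter at least $(n-1)w$. The $n$-th closest of them to a given $v_*$ is therefore at distance at least $(n-1)w/2$ from it. Since $-1\le\kappa<0$,
\[
\sum_{j\in J}\big(w_j+|v_*-u_j|\big)^\kappa\lesssim w^\kappa\sum_{n=1}^Vn^\kappa\lesssim w^\kappa\,V^{1+\kappa}\log V .
\]
We insert this in \eqref{Esum}, summing over $j$ before integrating, and obtain
\begin{equation}\label{IIfar}
\begin{split}
II_2&\lesssim V^{\kappa-5}\log V\int_\delta^{t_0}\tau^{-2}\Big(\frac\delta\tau\Big)^\gamma\,\frac{d\tau}\tau\\
&\lesssim\big(V^{\kappa-5+2a}+V^{\kappa-5-\gamma a}\big)(\log V)^2 .
\end{split}
\end{equation}
The first exponent is negative because $a<2$. As $\gamma<0$, the second is strictly less than $\kappa-5-2\gamma=4s-\kappa-5\le0$.

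The estimates \eqref{Iest}--\eqref{IIfar} give \eqref{goal}, and Lemma \ref{arrival} is proved. \qed

\section{Construction of the data and proof of the theorems}\label{sec:end}

\subsection{The exponents}
We fix a countable set $\mathcal A$ of pairs $(a,k)$ with $0<a<a_*$ and $k>\ell$. In the Boltzmann case $\mathcal A$ consists of a single pair with
\begin{equation}\label{choiceB}
\ell<k<\kappa-1+2a ,
\end{equation}
which exists because $\ell<k_*$. Since $\ell\ge2$, this forces $a>a_0>1$. In the Landau case $\ell=a_*=2$ and $\kappa=-1$. For each $n\ge1$ we can then choose $a_n<2$ and $k_n$ with
\begin{equation}\label{choiceL}
2<k_n<\kappa-1+\Big(2+\frac1n\Big)a_n ,
\end{equation}
and we let $\mathcal A=\{(a_n,k_n):n\ge1\}$.

\subsection{The set $\mathcal G$}
Let $\mathcal D$ be a countable dense subset of $(0,\infty)\times\R^3$. We define $\mathcal G$ to be the set of $f_0\in X_\ell$ which, for each $P\in\mathcal D$ and each $(a,k)\in\mathcal A$, carry the beam $(P,a,k,V)$ for infinitely many $V$.

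Fix $P$ and $(a,k)$, and write $g_V=\lambda\Phi(0,\cdot,\cdot)$. If $f_0\ge g_V$, then $f_0$ carries this beam. Indeed, $\Phi\le1$ gives $\beta_\lambda(f_0)\ge\lambda\Phi(0)/2$, and
\[
\frac\lambda2\int_{\R^6}dx\,dv\,\Phi(0,x,v)^2=2c_0V^{-k}.
\]
Next, $g_V\le\lambda=V^{3a-k-4}$, which tends to zero because $a<2<k$. For large $V$ we have $|x|\approx|v|\approx V$ on the support of $g_V$, since $t_0>0$. Hence
\begin{equation}\label{small}
\|g_V\|_{L^\infty}+\int_{\R^6}dx\,dv\,\big(\ang x^\ell+\ang v^\ell\big)g_V\lesssim\lambda+V^{\ell-k}\longrightarrow0 .
\end{equation}
Since $g_V\le1$, we also have $0\le h(f_0+g_V)-h(f_0)\le(2+f_0)g_V$. It follows that $f_0+g_V\to f_0$ in $X_\ell$, for every $f_0\in X_\ell$.

Condition \eqref{carry} is open in $X_\ell$, because $\beta_\lambda$ is Lipschitz. So for each $n$, the data which carry the beam $(P,a,k,V)$ for some $V\ge n$ form an open dense set. The set $\mathcal G$ is a countable intersection of such sets. By Baire's theorem it is a dense $G_\delta$.

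To construct $g$, list the elements of $\mathcal D\times\mathcal A$ in a sequence in which each occurs infinitely often. For the $n$-th entry choose a beam $g_{V_n}$, with $V_n\ge2V_{n-1}$ when $n\ge2$. Take $V_n$ so large that the left side of \eqref{small} is at most $2^{-n}\varepsilon$ and that the support lies in $\{|x|\ge1/\varepsilon,\ |v|\ge1/\varepsilon\}$. The sum $g=\sum_{n\ge1}g_{V_n}$ is locally finite. It is therefore smooth, and it satisfies the bounds in Theorem \ref{main}. Every $f_0\in X_\ell$ with $f_0\ge g$ carries all of these beams, and so belongs to $\mathcal G$.

\subsection{Conclusion}
\begin{proof}[Proof of Theorems \ref{main} and \ref{mainL}]
It remains to prove (i), (i$'$) and (ii). Let $f$ be a solution on $[0,T)$ with $f_0\in\mathcal G$, and let $U\subset(0,T)\times\R^3$ be open and nonempty.

Suppose that (i), respectively (i$'$), fails. By Lemma \ref{morrey}, the estimate \eqref{morreyest} holds at some $P\in\mathcal D\cap U$. In the Boltzmann case $\alpha=0$. In the Landau case we may decrease $\alpha$ so that $\alpha=1/n$ for some $n$. By \eqref{choiceB} or \eqref{choiceL}, there is $(a,k)\in\mathcal A$ with
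\begin{equation}\label{final}
k<\kappa-1+(2+\alpha)a .
\end{equation}
By Lemma \ref{mass}, the estimate \eqref{massest} holds at $P$. So Lemma \ref{arrival} gives \eqref{arrivalest} for infinitely many $V$. For these $V$,
\[
\delta\,V^{\kappa-k-1}\lesssim\int_{Z_{6\delta}(P)}dt\,dx\int_{\R^3}dv\,\ang v^\kappa f\lesssim\delta^{3+\alpha}.
\]
Thus $V^{\kappa-1+(2+\alpha)a-k}$ stays bounded along a sequence $V\to\infty$. This contradicts \eqref{final}.

Suppose finally that $\rho\in L^\infty(U)$, and take $P\in\mathcal D\cap U$. Since $\rho$ is weakly continuous in time and $\mu<3$, the estimate \eqref{massest} holds at $P$. Use the pair \eqref{choiceB} in the Boltzmann case, and the pair $(a_1,k_1)$ in the Landau case. In both cases $k<3a-1$; in the first, this is because $\kappa<1<a$. The left side of \eqref{arrivalest} is now $O(\delta^4)$. So Lemma \ref{arrival} shows that $V^{3a-1-k}$ stays bounded along a sequence $V\to\infty$, which is again a contradiction.
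\end{proof}

\section*{Appendix: Renormalized solutions satisfy Definition \ref{def:sol}}

We recall what is proved in \cite{AV} for the Boltzmann equation and in \cite{V96,AV04} for the Landau equation. Let $f_0\in X_2$, and write $H(f)=\int f\log f\,dx\,dv$. There is a nonnegative $f\in C([0,\infty);\mathcal D'(\R^6))$ with $f(0)=f_0$ such that
\[
\sup_{0\le t\le T}\int_{\R^6}dx\,dv\,f\,\big(1+|x|^2+|v|^2+|\log f|\big)<\infty,\qquad H(f(t))\le H(f_0),
\]
for all finite $T$ and all $t\ge0$. For $\beta=\beta_\lambda$ it satisfies, in the sense of distributions,
\begin{equation}\label{AVform}
(\partial_t+v\cdot\nabla_x)\beta(f)\ \ge\ \cQ(f,\beta(f))-\big[\beta(f)-f\beta'(f)\big](S*f)+\mathcal R .
\end{equation}
The first term on the right is defined by duality:
\[
\int dv\,\cQ(f,\beta(f))\,\phi=\int dv\,dv_*\,f_*\,\beta(f)\,\cT\phi .
\]
In the Boltzmann case the second term comes from the cancellation lemma of \cite{ADVW,AV}, and
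\[
\mathcal R=\int dv_*\,d\sigma\,B\,f(v_*')\,\big[\beta(f)+\beta'(f)(f(v')-f)-\beta(f(v'))\big].
\]
In the Landau case $\mathcal R=-\beta''(f)\,\bar A\nabla_vf\cdot\nabla_vf$, with $\bar A=(|z|^{-1}\Pi)*f$. In both cases $\mathcal R\ge0$, because $\beta$ is concave. The difference between the two sides of \eqref{AVform} is the defect measure. Finally, $f$ is a weak $L^1$ limit of solutions of approximate problems, which conserve mass locally and have uniformly bounded energy on bounded time intervals.

Property (c) follows from \eqref{AVform} by dropping $\mathcal R$ and using
\[
0\le\beta_\lambda(y)-y\beta_\lambda'(y)=\frac{\lambda y^2}{(\lambda+y)^2}\le\lambda .
\]
Property (b) passes to the weak limit, since it is linear in $f$ and the energy bound controls the large velocities.

For (a), only the strong attainment of the datum needs an argument. For $y_1,y_2\ge0$, not both zero, we have
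\[
\frac{(y_1-y_2)^2}{2(y_1+y_2)}\le y_1\log y_1+y_2\log y_2-(y_1+y_2)\log\frac{y_1+y_2}2 .
\]
Together with $H(f(t))\le H(f_0)$, this gives
\[
\int_{\R^6}dx\,dv\,\frac{(f(t)-f_0)^2}{2(f(t)+f_0)}\le2H(f_0)-2H\Big(\frac{f(t)+f_0}2\Big).
\]
By the bounds above, $f(t)\to f_0$ weakly in $L^1$ as $t\to0$. The functional $H$ is weakly lower semicontinuous on sets with bounded mass and second moments. Hence the left side tends to zero, and the Cauchy--Schwarz inequality gives $f(t)\to f_0$ in $L^1$.

\end{document}
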